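\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}

\title[A 2d cubic Schr\"odinger model on rough domains]{Global dynamics of a renormalized 2d cubic Schr\"odinger model on rough domains}
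\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wick-ordered version of the defocusing equation
$$(\imath\partial_t-A)u=|u|^2u+\imath\kappa A^{-1/2}\dot W,\qquad A=1-\Delta,$$
on a bounded planar domain with Dirichlet boundary condition. The initial condition is zero or a Gaussian free field, and $\dot W$ is a space-time white noise. The domain may be any Lipschitz domain, or any simply connected domain whose boundary has box dimension less than $2$.

We prove that the Galerkin approximations converge globally in time, and that the limit is pathwise unique in a class defined by its time marginals. For $\kappa=0$, this gives a flow preserving the Gibbs measure, without any symmetry assumption. For $\kappa>0$, it gives global solutions below $L^2$ in a situation with no invariant measure.

The proof treats the product with the free field as a random operator. It uses no dispersive estimate at the boundary.
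\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General considerations}

The subject of this article is the defocusing cubic Schr\"odinger model on a bounded domain $\Omega\subset\R^2$, with randomness in the data, in the forcing, or in both:
\begin{equation}\label{model}
(\imath\partial_t-A)u=|u|^2u+\imath\kappa A^{-1/2}\dot W,\qquad u(0)=\sqrt{\vt_0}\,\phi,\qquad t\ge0,\ x\in\Omega .
\end{equation}
Here $A=1-\Delta$ with Dirichlet boundary condition, $\kappa,\vt_0\ge0$, $\dot W$ is a complex space-time white noise, and $\phi$ is an independent complex Gaussian free field with covariance $A^{-1}$. At time $t$, the solution of the linear equation is a free field with covariance $\vt_tA^{-1}$, where
$$\vt_t:=\vt_0+\kappa^2t .$$
Such a field is not a function, so the cubic term has to be renormalized. We have two goals.

\smallskip\noindent
$(i)$ For $\kappa=0$, construct a \emph{flow} preserving the Gibbs measure, with no symmetry and very little regularity of the boundary.

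\smallskip\noindent
$(ii)$ For $\kappa>0$, construct \emph{global} solutions, although mass and energy are infinite and the noise keeps heating the system.

\smallskip
These goals belong to two branches of the literature.

The first branch concerns invariant Gibbs measures and starts with Bourgain \cite{B94,B96}, who treated the cubic equation on $\mathbb T^2$. Deng, Nahmod and Yue \cite{DNY1} extended his theorem to all odd powers. Burq, Camps, Sun and Tzvetkov \cite{BCST} developed a probabilistic theory on the sphere, and announced there the case of the Gibbs measure. On planar domains, the flows constructed so far concern \emph{radial} solutions on the disc: see Tzvetkov \cite{Tz06,Tz08}, Bourgain and Bulut \cite{BB1}, and Forlano and Wang \cite{FW}. Radial free fields are functions, and no renormalization is involved. Without symmetry, Burq, Thomann and Tzvetkov \cite{BTT} and Oh and Thomann \cite{OT} obtained by compactness solutions whose law is the Gibbs measure at every time. Their method gives neither uniqueness nor convergence of the approximations. To our knowledge, these two questions have remained open even for the disc.

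The second branch concerns additive noise. The global results for \eqref{model} and its variants that we know of in dimension two require a noise smooth enough for the solution to be a function: see de Bouard and Debussche \cite{dBD} or Cheung and Mosincat \cite{CM}. The \emph{wave} equation with a log-correlated linear solution was globalized by Gubinelli, Koch, Oh and Tolomeo \cite{GKOT}, using a smoothing effect that has no counterpart here. For a quadratic Schr\"odinger equation on the circle with fractional noise, Deya, Fukuizumi and Thomann \cite{DFT} obtained local solutions in a space of distributions. They compensate for the lack of smoothing by regarding the time-integrated product with the Gaussian field as a \emph{random operator}. Its resonant part is split off, and the norm of the rest is estimated stochastically. This idea, which has its roots in \cite{B96}, is our starting point.

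\smallskip
Let $\delta(x):=\operatorname{dist}(x,\Omega^c)$. We assume throughout that, for some $\gamma\in(0,\frac12]$ and $C>0$:

\smallskip\noindent
\textbf{(G1)} For $x\in\Omega$ and $r\ge\delta(x)$, a Brownian motion started at $x$ leaves $B(x,r)$ before leaving $\Omega$ with probability at most $C(\delta(x)/r)^\gamma$.

\smallskip\noindent
\textbf{(G2)} For $r>0$, the set $\{x\in\Omega:\delta(x)\le r\}$ has area at most $Cr^\gamma$.

\smallskip
Both conditions hold for Lipschitz domains. Condition (G1) holds for every bounded simply connected domain, by the Beurling estimate \cite{Law}. Condition (G2) holds whenever $\partial\Omega$ has upper box dimension less than $2$. Discs, polygons, slit domains and the von Koch snowflake are thus all covered.

Let $(e_j)$ be a real orthonormal basis of $L^2(\Omega)$ with $Ae_j=\la_j^2e_j$, $\la_j\ge1$. Let $E_N$ be the projector onto the modes $\la_j\le N$, and let $H^s$ be the space with norm $\|A^{s/2}\cdot\|_{L^2}$. We write
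$$\phi=\sum_j\la_j^{-1}g_je_j,\qquad W(t)=\sum_jW_j(t)e_j ,$$
with independent standard complex Gaussian variables $g_j$ and Brownian motions $W_j$, normalized by $\E|g_j|^2=\E|W_j(1)|^2=1$. The law of $\sqrt\vt\,\phi$ is denoted by $\mu_\vt$, and $\mu:=\mu_1$. For $N\ge2$, set
\begin{gather*}
\sigma_N(x):=\sum_{\la_j\le N}\la_j^{-2}e_j(x)^2,\qquad F_N(\vt,u):=\big(|E_Nu|^2-2\vt\sigma_N\big)E_Nu,\\
V_N(\vt,u):=\frac12\int_\Omega\big(|E_Nu|^4-4\vt\sigma_N|E_Nu|^2+2\vt^2\sigma_N^2\big).
\end{gather*}
We omit the argument $\vt$ when it equals $1$. The renormalized approximation of \eqref{model} is
\begin{equation}\label{trunc}
(\imath\partial_t-A)u^N=E_NF_N(\vt_t,u^N)+\imath\kappa A^{-1/2}\dot W,\qquad u^N(0)=\sqrt{\vt_0}\,\phi .
\end{equation}
Its counterterm $2\vt_t\sigma_N$ is explicit and deterministic. The Gibbs measure is $\rho:=\mathcal Z^{-1}e^{-V_\infty}\mu$, where $V_\infty=\lim V_N$.

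\begin{theorem}\label{main}
Assume {\rm(G1)} and {\rm(G2)}, and let $\kappa,\vt_0\ge0$.

\smallskip\noindent
$(i)$ There is a process $u$, with paths in $C(\R_+;H^{-\eps})$ for every $\eps>0$, with the following property. For each $T>0$ there is $\alpha>0$ such that, for all $\eps,k>0$,
$$\PP\Big(\sup_{t\le T}\|u^N(t)-u(t)\|_{H^{-\eps}}>e^{-(\log N)^\alpha}\Big)\le C_{T,\eps,k}(\log N)^{-k}.$$
In particular, $u^N\to u$ in probability, and almost surely along dyadic $N$.

\smallskip\noindent
$(ii)$ The process $u$ is an admissible solution of the renormalized equation, in the sense of Definition~\ref{def}. Two admissible solutions with the same initial value and the same noise coincide almost surely.

\smallskip\noindent
$(iii)$ Let $\kappa=0$ and $\vt_0=1$. Then $u(t)=\Phi_t(\phi)$, where the measurable maps $(\Phi_t)_{t\in\R}$ preserve $\rho$ and satisfy $\Phi_{t+s}=\Phi_t\circ\Phi_s$ $\rho$-almost everywhere. Any solution $u'$ whose law is $\rho$ at every time satisfies $u'(t)=\Phi_t(u'(0))$ almost surely.
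\end{theorem}

\begin{remark}
By $(iii)$, stationary solutions of the kind built in \cite{BTT,OT} are determined by their initial value. The choice $\vt_0=0<\kappa$ gives global solutions of the forced equation starting from zero.
\end{remark}

\begin{remark}
Strichartz estimates lose derivatives already on smooth domains \cite{BSS}. Under (G1)--(G2), the domain may contain almost closed rooms of all sizes, in which waves remain confined at the scale of their wavelength. We will never follow a wave up to the boundary.
\end{remark}

\subsection{Reformulation of the problem and outline of the strategy}

We do not use a fixed point argument. We compare two solutions $u_1,u_2$ through their low frequencies $v_j=P_nu_j$, where $P_n$ is a Lipschitz cut-off at frequency $n$. Set $L=\log n$ and $w=v_1-v_2$.

\smallskip
\emph{Step 1.} The law of $u^N(t)$ is controlled by $\mu_{\vt_t}$, uniformly in $N$. Gaussian estimates therefore apply to the solution at each fixed time. They also show that it is close to a free wave on short intervals.

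\smallskip
\emph{Step 2.} Each $v_j$ solves the ordinary cubic equation, with a real potential, up to an error of size $n^{-\nu}$ in $L^2$. Neglecting this error, we have
$$\frac d{dt}\|w\|_{L^2}^2=\Imag\int_\Omega(v_1^2+v_2^2)\,\overline w^{\,2}.$$

\emph{Step 3.} The bound $\|v_j\|_{L^\infty}^2\lesssim L^2$ is too weak to exploit this identity. We show that, after a short time average, the right-hand side is given by a random operator of norm $\lesssim L\log L$. This rate satisfies Osgood's condition, and an iteration over $n$ concludes the proof.

\smallskip
The boundary matters mainly in Step 3. At a point $x$, the frequencies much larger than $1/\delta(x)$ disperse as in the plane before they reach $\partial\Omega$. The frequencies much smaller than $1/\delta(x)$ are suppressed by the Dirichlet condition. Only $O(\log L)$ dyadic scales are left in between, and a supremum bound on these costs exactly $L\log L$.

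Several ingredients have a history. The logarithmic stability argument is due to Yudovich \cite{Yud}. It was applied to the cubic equation on domains, at finite energy, by Vladimirov \cite{Vla} and Ogawa \cite{Oga}. It was combined with invariant measures in \cite{B00,BB2,BS}. Uniqueness classes defined through marginals come from the theory of Lagrangian flows \cite{CDL}. Reference measures whose temperature grows in time were used for KdV in \cite{OQS}, and our inequality \eqref{FK} is of Jarzynski type \cite{Jar}. Lemma~\ref{lem:av} is a form of velocity averaging \cite{GLPS}. The bound by flattenings in Section~\ref{sec:op} is the iterated noncommutative Khintchine inequality \cite{HP}, closely related to the random tensor estimate of \cite{DNY2}.

\section{Main results}

\subsection{Admissible solutions}

We first give a meaning to the limiting objects. The following statement is essentially known \cite{OT}. We prove it in Section~\ref{sec:gauss} under our assumptions.

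\begin{proposition}\label{prop:gauss}
As $N\to\infty$, both $F_N$ and $E_NF_N$ converge in $L^2(\mu;H^{-\eps})$, for every $\eps>0$, to the same limit $F_\infty$. Moreover $V_N\to V_\infty$ and $e^{-V_N}\to e^{-V_\infty}$ in $L^p(\mu)$ for every $p<\infty$.
\end{proposition}

We fix a Borel version of $F_\infty$. We set $F_\infty(\vt,u):=\vt^{3/2}F_\infty(u/\sqrt\vt)$ for $\vt>0$, $F_\infty(0,\cdot):=0$ and $E_\infty:=\mathrm{Id}$. The same scaling relation holds for finite $N$.

\begin{definition}\label{def}
Let $N\in[2,\infty]$, and let $W$ be a cylindrical Brownian motion on some probability space. A process $u$, with paths in $C(\R_+;H^{-\eps})$ for every $\eps>0$, is an \emph{admissible solution of order $N$} if the two conditions below hold.

\smallskip\noindent
$(a)$ For all $T,k>0$ there is $\Lambda_{T,k}$ such that, for all $t\le T$ and all Borel sets $B\subset H^{-1}$,
\begin{equation}\label{adm}
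\PP(u(t)\in B)\le\Lambda_{T,k}\big(1+|\log\mu_{\vt_t}(B)|\big)^{-k}.
\end{equation}
$(b)$ With $\Psi(t):=\kappa\int_0^te^{-\imath(t-s)A}A^{-1/2}dW(s)$, almost surely and for all $t\geq 0$,
\begin{equation}\label{mild}
u(t)=e^{-\imath tA}u(0)-\imath\int_0^te^{-\imath(t-s)A}E_NF_N(\vt_s,u(s))\,ds+\Psi(t).
\end{equation}
The \emph{renormalized equation} is the case $N=\infty$.
\end{definition}

Condition $(a)$ implies that the law of $u(t)$ is absolutely continuous with respect to $\mu_{\vt_t}$. We will see in Section~\ref{sec:transfer} that it also makes the integral in \eqref{mild} converge. It holds, for instance, if the densities are bounded in $L^2(\mu_{\vt_t})$ locally in time.

\begin{proposition}\label{prop:apriori}
For finite $N$, equation \eqref{trunc} has a unique global solution. It is admissible, with constants $\Lambda_{T,k}$ independent of $N$.
\end{proposition}

\begin{notation}
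We work on a fixed bounded time interval. Implicit constants may depend on this interval, on $\Omega,\kappa,\vt_0$ and on the constants in \eqref{adm}, but never on $N$ or $n$. We write $X=\co(\Lambda)$ if $\|X\|_{L^q(\PP)}\lesssim_q\Lambda$ for every $q<\infty$. The symbol $\|\cdot\|$ denotes the $L^2(\Omega)$ norm or the corresponding operator norm, and $\langle f,h\rangle=\int f\bar h$.

The parameter $n$ is large and $L:=\log n$. A \emph{multiplier} is an operator $m(A)=m(A)E_{n^2}$ with $|m|\le1$. We fix a Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. We set
$$P_n:=\chi(A/n^2),\quad\chi_j:=\chi(\la_j^2/n^2),\quad\tilde\sigma_n:=\sum_j\chi_j^2\la_j^{-2}e_j^2,\quad G_n(\vt,v):=(|v|^2-2\vt\tilde\sigma_n)v.$$
We will see in Lemma~\ref{lem:weyl} that $\tilde\sigma_n\lesssim L$.
\end{notation}

\begin{proposition}\label{prop:basic}
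Let $u$ be an admissible solution of order $N$. Then $\sup_{t\le T}\|u(t)\|_{H^{-\eps}}=\co(1)$. For $2\le R\le N$ and $h\in L^2$,
\begin{equation}\label{tail}
\langle (F_N-F_R)(\vt_t,u(t)),h\rangle=\co(R^{-1}\log R\,\|h\|).
\end{equation}
For every multiplier and every $s\in[0,1]$,
\begin{equation}\label{free}
\|m(A)u(t)\|_{L^\infty}=\co(L),\qquad\big\|m(A)\big(u(t+s)-e^{-\imath sA}u(t)\big)\big\|_{L^\infty}=\co(s^{1/2}L^3).
\end{equation}
\end{proposition}

\subsection{The equation for the low frequencies}

From now on, $\nu:=\gamma/40$.

\begin{proposition}\label{prop:comm}
Let $u$ be an admissible solution of order $N\in[n^2,\infty]$, and let $v:=P_nu$. Then
$$v(t)=e^{-\imath tA}v(0)-\imath\int_0^te^{-\imath(t-s)A}G_n(\vt_s,v(s))\,ds+P_n\Psi(t)+r(t),$$
with $\sup_{t\le T}\|r(t)\|=\co(n^{-2\nu})$.
\end{proposition}

\subsection{The product as a random operator}

Let $\tau:=L^{-12}$. Given a distribution $\varphi$, define a bilinear form on $\Ran E_n\subset L^2$ by
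$$\mathcal B_\varphi(f,f'):=\frac1\tau\int_0^\tau ds\int_\Omega\big(\overline{e^{-\imath sA}P_n\varphi}\big)^2\,(e^{-\imath sA}f)\,(e^{-\imath sA}f').$$

\begin{proposition}\label{prop:op}
There is $C_0=C_0(\Omega)$ such that $\mu\big(\{\varphi:\|\mathcal B_\varphi\|>C_0L\log L\}\big)\le1/n$ for all large $n$.
\end{proposition}

\subsection{Stability of the solutions}

With these propositions, which are proved in the later sections, we obtain the central estimate.

\begin{theorem}\label{thm:stab}
Let $2\le N<\infty$. Let $u_1,u_2$ be admissible solutions of orders $N_1,N_2\in[N,\infty]$, with the same initial value and the same noise. For each $T$ there is $\alpha>0$ such that, for all $\eps,k>0$,
$$\PP\Big(\sup_{t\le T}\|u_1(t)-u_2(t)\|_{H^{-\eps}}>e^{-(\log N)^\alpha}\Big)\lesssim_{\eps,k}(\log N)^{-k}.$$
\end{theorem}

\begin{proof}
We may assume that $N$ is large. We apply the previous propositions on $[0,T+2]$.

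\smallskip\noindent
\emph{Step 1: A good event.} Fix a large $n\le\sqrt N$ and a deterministic time $t_0\le T$. Let $t_i:=t_0+i\tau$ and $I_i:=[t_i,t_{i+1}]$, for those $i$ with $t_i\le T+1$. For $j=1,2$, let $v_j,r_j$ be given by Proposition~\ref{prop:comm}. Set
$$z_{j,i}(t):=e^{-\imath(t-t_i)A}v_j(t_i),\qquad\mathfrak s(t):=L+\|v_1(t)\|_{L^\infty}^2+\|v_2(t)\|^2_{L^\infty}.$$
Consider the event on which, for all $i$ and $j$,
\begin{equation}\label{good}
\begin{gathered}
\sup_t\|r_j(t)\|\le n^{-3\nu/2},\qquad\int_{I_i}\mathfrak s\le\tau L^3,\qquad\int_{I_i}\|v_j^2-z_{j,i}^2\|_{L^\infty}\le\tau,\\
\|\mathcal B_{u_j(t_i)}\|\le C_0\vt_{T+2}\,L\log L .
\end{gathered}
\end{equation}
By \eqref{free}, the two integrals are $\co(\tau L^2)$ and $\co(\tau^{3/2}L^4)=\co(\tau L^{-2})$. The last condition is governed by Proposition~\ref{prop:op}, scaling and \eqref{adm}. There are $O(L^{12})$ intervals. Hence, by Markov's inequality, \eqref{good} fails with probability $\lesssim_kL^{-k}$ for every $k$.

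\smallskip\noindent
\emph{Step 2: A pathwise estimate.} Assume \eqref{good}. Set
$$w:=v_1-v_2,\qquad\tilde w:=w-(r_1-r_2),\qquad d:=2n^{-3\nu/2},\qquad y:=\|\tilde w\|+d\ge\|w\| .$$
The noise cancels in the difference. Thus $\tilde w$ is a mild $L^2$ solution of $(\imath\partial_t-A)\tilde w=H$, where
$$H:=G_n(\vt_t,v_1)-G_n(\vt_t,v_2)=\big(|v_1|^2+|v_2|^2-2\vt_t\tilde\sigma_n\big)w+v_1v_2\overline w .$$
We have $\|H\|\lesssim\mathfrak s\,y$, and $\tau L^3$ is small. With $y_i:=y(t_i)$, it follows that for $t\in I_i$
\begin{equation}\label{wfree}
y(t)\le2y_i,\qquad\|w(t)-e^{-\imath(t-t_i)A}w(t_i)\|\lesssim\tau L^3y_i+d .
\end{equation}
Since $2v_1v_2=v_1^2+v_2^2-w^2$, we have
$$\frac d{dt}\|\tilde w\|^2=2\Imag\langle H,w\rangle+O(\mathfrak s\,y\,d)=\Imag\int_\Omega(v_1^2+v_2^2)\overline w^{\,2}+O(\mathfrak s\,y\,d).$$
Integrate over $I_i$. Replacing $v_j$ by $z_{j,i}$ costs $O(\tau y_i^2)$. By \eqref{wfree}, replacing then $w$ by the free wave issued from $w(t_i)$ costs $O(\tau L^3y_i(\tau L^3y_i+d))$. What remains is
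$$\tau\sum_{j=1,2}\Imag\overline{\mathcal B_{u_j(t_i)}(w(t_i),w(t_i))}.$$
Consequently, $Y_i:=\|\tilde w(t_i)\|^2+L^6d^2$ satisfies $Y_{i+1}\le(1+C\tau L\log L)Y_i$, and so
$$\|w(t)\|\lesssim e^{C(t-t_0)L\log L}\big(\|w(t_0)\|+L^3d\big),\qquad t_0\le t\le T+1 .$$
For large $n$ we have $L^3d\le n^{-\nu}$. There is therefore $c_0>0$ such that, on the event \eqref{good},
\begin{equation}\label{onestep}
\|P_n(u_1-u_2)(t_0)\|\le n^{-\nu}\quad\Longrightarrow\quad\sup_{0\le t-t_0\le c_0/\log L}\|P_n(u_1-u_2)(t)\|\le n^{-\nu/2}.
\end{equation}

\smallskip\noindent
\emph{Step 3: Iteration.} Define
$$n_0:=\sqrt N,\quad n_{l+1}:=\sqrt{n_l},\quad L_l:=\log n_l,\qquad s_0:=0,\quad s_{l+1}:=s_l+c_0/\log L_l .$$
Since $\log L_l=\log L_0-l\log2$, comparison with an integral gives
$$s_{l+1}\ge\frac{c_0}{\log2}\,\log\frac{\log L_0}{\log L_l}.$$
Let $l_*$ be the first index with $s_{l_*+1}\ge T$. The last inequality shows that $L_{l_*}\ge\frac12L_0^{\alpha'}$, with $\alpha':=2^{-T/c_0}$. In particular, all the $n_l$ with $l\le l_*$ are large.

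We have $P_{n_{l+1}}=P_{n_{l+1}}P_{n_l}$ and $n_l^{-\nu/2}=n_{l+1}^{-\nu}$. So the conclusion of \eqref{onestep} for $(n_l,s_l)$ implies its hypothesis for $(n_{l+1},s_{l+1})$. The hypothesis holds for $l=0$. Writing $n_*:=n_{l_*}$, we obtain
$$\sup_{t\le T}\|P_{n_*}(u_1-u_2)(t)\|\le n_*^{-\nu/2}$$
outside an event of probability $\lesssim\sum_{l\le l_*}L_l^{-k}\lesssim L_{l_*}^{-k}$. Finally, Proposition~\ref{prop:basic} gives
$$\sup_{t\le T}\|(1-P_{n_*})u_j(t)\|_{H^{-\eps}}=\co(n_*^{-\eps/2}).$$
Since $k$ is arbitrary, the theorem follows for any $\alpha<\alpha'$.
\end{proof}

\subsection{Convergence of the renormalized solutions}

\begin{proof}[Proof of Theorem~\ref{main}]
$(i)$--$(ii)$ By Proposition~\ref{prop:apriori} and Theorem~\ref{thm:stab}, $(u^N)$ is Cauchy in probability in $C([0,T];H^{-\eps})$, for all $T$ and $\eps$. Let $u$ be its limit. Inequality \eqref{adm} passes to the limit for open sets $B$, and then extends to Borel sets by outer regularity of $\mu_{\vt_t}$.

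The proof of \eqref{tail} only uses \eqref{adm}, so \eqref{tail} holds both for $u^N$ and for $u$, the latter with $N=\infty$. For fixed $R$, $\langle F_R(\vt_t,u^N(t)),e_j\rangle$ converges in probability to $\langle F_R(\vt_t,u(t)),e_j\rangle$, with bounded moments. Letting $N\to\infty$ and then $R\to\infty$, we obtain
$$\langle F_N(\vt_t,u^N(t)),e_j\rangle\longrightarrow\langle F_\infty(\vt_t,u(t)),e_j\rangle\quad\text{in }L^1([0,T]\times\PP).$$
Hence $u$ satisfies \eqref{mild} with $N=\infty$. Theorem~\ref{thm:stab}, applied to $u^N$ and $u$, gives the rate in $(i)$. The Borel--Cantelli lemma gives the almost sure convergence. Uniqueness is the case $N_1=N_2=\infty$ of Theorem~\ref{thm:stab}, in which $N$ is arbitrary.

\smallskip
$(iii)$ Here $u^N(t)=\Phi_t^N(\phi)$ for a deterministic flow $\Phi^N$. This flow preserves $e^{-V_N}\mu$, by Liouville's theorem and conservation of energy. The maps $\Phi^N_t$ converge in $\mu$-measure to $\Phi_t$, and $e^{-V_N}\to e^{-V_\infty}$ in $L^1(\mu)$. Testing against bounded continuous functions shows that $\Phi_t$ preserves $\rho$. Negative times are obtained from the symmetry $u(t)\mapsto\overline{u(-t)}$.

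Since $\rho(B)\lesssim\mu(B)^{1/2}$, any solution $u'$ with law $\rho$ at every time is admissible. So is $t\mapsto\Phi_t(u'(0))$, and the two coincide by $(ii)$. Applying this to $u'(t)=\Phi_{t+s}(\varphi)$, with $\varphi$ of law $\rho$, gives the group property.
\end{proof}

\begin{remark}
Our uniqueness class is defined in terms of laws, and we do not obtain a decomposition of the solution as in \cite{B96,DNY1}. We do not prove convergence of the untruncated equation with smoothed data. The argument also uses both the cubic structure and the Dirichlet condition, so higher powers and the Neumann problem are not covered.
\end{remark}

It remains to prove the five propositions above. Section~\ref{sec:det} contains the deterministic tools. Section~\ref{sec:fixed} is devoted to Propositions~\ref{prop:gauss}, \ref{prop:apriori} and \ref{prop:basic}, Section~\ref{sec:comm} to Proposition~\ref{prop:comm}, and Section~\ref{sec:op} to Proposition~\ref{prop:op}. Three elementary lemmas are proved in the appendix.

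\section{Preliminary estimates and deterministic controls}\label{sec:det}

\subsection{Spectral bounds}

\begin{lemma}\label{lem:weyl}
For $x\in\Omega$ and $R\ge1$,
$$\sum_{\la_j\le R}e_j(x)^2\lesssim R^2\min\big(1,R\delta(x)\big)^{\gamma/2},\qquad\sigma_R(x)\lesssim\log\big(2+R\delta(x)\big).$$
\end{lemma}

\begin{lemma}\label{lem:net}
There is $C$ such that, for all $R\ge2$ and $S\subset\Omega$, some subset $S'\subset S$ with $\#S'\lesssim R^C$ satisfies
$$\sup_S|f|\le\max_{S'}|f|+CR^{-2}\|f\|\qquad\text{for all }f\in\Ran E_R .$$
\end{lemma}

We use Lemma~\ref{lem:net} together with the following observation. If $p\ge L$, the $L^p$ norm of a maximum of $n^{O(1)}$ random variables is at most a constant times the largest of their $L^p$ norms.

\subsection{Whitney layers}

Take a Whitney decomposition of $\Omega$ into dyadic squares \cite[Chapter VI]{Stein}. For dyadic $D$, let $S_D$ be the union of the squares of side $1/D$. Then
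$$1/D\le\delta\le8/D\quad\text{on }S_D,$$
and $D\gtrsim1$ whenever $S_D\neq\emptyset$. Given an integer $K\geq 1$, cut each Whitney square into $K^2$ equal \emph{cells}. Let $\Pi$ be the orthogonal projector that replaces a function by its mean on each cell. Its kernel satisfies
\begin{equation}\label{Pi}
\int\Pi(x,y)^2dx=(KD)^2\quad(y\in S_D),\qquad\text{so that}\qquad\sum_j\|\1_{S_D}\Pi(e_jh)\|^2=(KD)^2\|\1_{S_D}h\|^2 .
\end{equation}

For $\Real\zeta>0$, let $p_\zeta(x,y)$ be the kernel of the Dirichlet semigroup $e^{\zeta\Delta}$, extended by zero. Let $h_\zeta(x):=(4\pi\zeta)^{-1}e^{-|x|^2/4\zeta}$. If $\zeta=a+\imath s$ and $b:=|\zeta|^2/(2a)$, a direct computation gives
\begin{equation}\label{square}
a\,|h_\zeta|^2=(8\pi)^{-1}h_b .
\end{equation}

\begin{lemma}\label{lem:par}
If $x\in S_D$ and $D^2b\le1$, then $\|p_\zeta(x,\cdot)-h_\zeta(x-\cdot)\|_{L^2(\R^2)}\lesssim a^{-1/2}D^2b$.
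\end{lemma}

\subsection{Time averages}

Fix a Schwartz function $\eta$ with $\int\eta=1$ such that $\hat\eta(\omega):=\int\eta(s)e^{\imath s\omega}ds$ is supported in $[-1,1]$. Set $\eta_\theta:=\theta^{-1}\eta(\cdot/\theta)$. For a function $F(s,x)$, seen as a multiplication operator, define
$$\ca_{M,\theta}F:=\int\eta_\theta(s)\,e^{\imath sA}E_MF(s)E_Me^{-\imath sA}\,ds,\qquad\|F\|_\theta^2:=\int\frac{\|F(s)\|^2}{\theta\langle s/\theta\rangle^2}\,ds .$$

\begin{lemma}\label{lem:av}
$(i)$ For all $M\ge1$ and $\theta>0$, one has $\|\ca_{M,\theta}F\|_{\HS}\lesssim M\|F\|_\theta$.

\noindent
$(ii)$ Assume that each $F(s)$ is supported in $S_D$ and satisfies $\Pi F(s)=0$. If $M\ge D\sqrt K$ and $\theta\ge\ell:=(MD\sqrt K)^{-1}$, then
$$\|\ca_{M,\theta}F\|_{\HS}\lesssim K^{-1/4}M\|F\|_\theta .$$
\end{lemma}

\begin{proof}
Item $(i)$ follows from $\|F(s)E_M\|_{\HS}\lesssim M\|F(s)\|$, which is a consequence of Lemma~\ref{lem:weyl}.For $(ii)$, let $a:=M^{-2}$. Then $E_M$ is the product of $e^{a\Delta/2}$ and a function of $A$ bounded by $e^{1/2}$. Let $I$ be an interval of length $\ell$, and let $G:=\eta_\theta F$. Expanding the trace, we get
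\begin{equation}\label{TT}
\Big\|\int_Ie^{\imath sA}E_MG(s)E_Me^{-\imath sA}ds\Big\|_{\HS}^2\lesssim M^2\int_{I^2}\big|\langle Q_{s-s'}G(s),G(s')\rangle\big|\,ds\,ds',
\end{equation}
where $Q_s$ is the operator on $L^2(S_D)$ with kernel $a|p_{a+\imath s}(x,y)|^2$.

For $|s|\le\ell$, the number $b=\frac12(M^{-2}+s^2M^2)$ satisfies $D^2b\le1/K$. By Lemma~\ref{lem:par}, \eqref{square} and the Cauchy--Schwarz inequality,
$$\sup_{x\in S_D}\int\big|a|p_{a+\imath s}(x,y)|^2-(8\pi)^{-1}h_b(x-y)\big|\,dy\lesssim K^{-1}.$$
Both kernels are symmetric. By Schur's test, $Q_s$ thus differs from the convolution by $(8\pi)^{-1}h_b$ by an operator of norm $O(K^{-1})$ on $L^2(S_D)$.

The function $G(s)$ has mean zero on cells of side $(KD)^{-1}$. Poincar\'e's inequality gives $|\langle G(s),\psi\rangle|\lesssim(KD)^{-1}\|G(s)\|\,\|\nabla\psi\|_{L^2(\R^2)}$, and therefore
$$\|h_{b/2}*G(s)\|_{L^2(\R^2)}\lesssim\min\big(1,(KD\sqrt b)^{-1}\big)\|G(s)\| .$$
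Since $b\geq s^2M^2/2$, we conclude that
$$|\langle Q_{s-s'}G(s),G(s')\rangle|\lesssim\Big(K^{-1}+\min\big(1,(MKD|s-s'|)^{-2}\big)\Big)\|G(s)\|\,\|G(s')\| .$$
The integral of the bracket over $s'\in I$ is $\lesssim\ell K^{-1/2}$. Hence \eqref{TT} is $\lesssim M^2K^{-1/2}\ell\int_I\|G\|^2$.

Now cut $\R$ into such intervals. We have $|\eta_\theta|\lesssim\omega:=\theta^{-1}\langle\cdot/\theta\rangle^{-2}$, and $\sum_I\ell\sup_I\omega\lesssim1$ because $\ell\le\theta$. The Cauchy--Schwarz inequality then gives $\sum_I(\ell\int_I\|G\|^2)^{1/2}\lesssim\|F\|_\theta$, which proves $(ii)$.
\end{proof}

The next lemma allows us to pass from sharp averages to band-limited ones.

\begin{lemma}\label{lem:smooth}
Let $Y$ be a random path in a Banach space. Assume that, for each $s_0$, the path $Y(s_0+\cdot)$ has the law of the image of $Y$ under a linear isometry. Then, for $p\ge1$ and $\tau',\theta>0$,
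$$\Big\|\frac1{\tau'}\int_0^{\tau'}Y\Big\|_{L^p}\le\Big\|\int\eta_\theta Y\Big\|_{L^p}+C\frac\theta{\tau'}\|Y(0)\|_{L^p}.$$
\end{lemma}

\begin{proof}
Write
$$\int_0^{\tau'}Y=\int_0^{\tau'}ds_0\int\eta_\theta(s)Y(s_0+s)\,ds+\int\eta_\theta(s)\Big(\int_0^{\tau'}Y-\int_s^{\tau'+s}Y\Big)ds,$$
and apply Minkowski's inequality. The last bracket has $L^p$ norm at most $2|s|\,\|Y(0)\|_{L^p}$.
\end{proof}

\section{Study of the stochastic objects I: fixed-time bounds}\label{sec:fixed}

\subsection{Gaussian estimates}\label{sec:gauss}

We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$. We use hypercontractivity \cite{Simon} in the following form: a Hilbert-valued polynomial $X$ of degree at most $d$ in the $g_j$'s satisfies $\|X\|_p\lesssim p^{d/2}\|X\|_2$ for $p\ge2$. To shorten formulas, we write $g_i,e_i,\la_i,\chi_i$ for $g_{j_i},e_{j_i},\la_{j_i},\chi_{j_i}$, $0\le i\le3$. With Wick products,
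$$F_N(\phi)=\sum_{\la_1,\la_2,\la_3\le N}\frac{:\!g_1\bar g_2g_3\!:}{\la_1\la_2\la_3}\,e_1e_2e_3,\qquad\E\Big|\sum k_{j_1j_2j_3}:\!g_1\bar g_2g_3\!:\Big|^2\le2\sum|k_{j_1j_2j_3}|^2 .$$

\begin{lemma}\label{lem:static}
The following bounds hold uniformly in $N$.

\noindent
$(i)$ If $2\le R\le N$, then $\|\langle F_N-F_R,h\rangle\|_2\lesssim R^{-1}\log R\,\|h\|$ and $\|V_N-V_R\|_2\lesssim R^{-1/2}$.

\noindent
$(ii)$ If $R\ge2$ and $h\in\Ran E_R$, then $\|\langle F_N,h\rangle\|_2\lesssim\log R\,\|A^{-1/2}h\|$.

\noindent
$(iii)$ For every multiplier and every $p\ge L$,
$$\big\|\|m(A)\phi\|_{L^\infty}\big\|_p\lesssim(pL)^{1/2},\qquad\big\|\|m(A)F_N\|_{L^\infty}\big\|_p\lesssim(pL)^{3/2}.$$
\end{lemma}

\begin{proof}
$(i)$ Group the terms according to the dyadic size $M\gtrsim R$ of the largest $\la_i$, and use Bessel's inequality in the corresponding index. The two variances are then bounded by $\sum_MM^{-2}\int\sigma_M^2|h|^2$ and $\sum_MM^{-2}\int\sigma_M^3$. Lemma~\ref{lem:weyl} gives the claim.

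$(ii)$ By $(i)$ we may assume $N\le R^2$. Let $h':=A^{-1}h$. The eigenfunctions are bounded and belong to $H_0^1(\Omega)$, and hence so does $e_1e_2e_3$. Therefore
$$\langle e_1e_2e_3,h\rangle=\int e_1e_2e_3\,\overline{h'}+\int\nabla(e_1e_2e_3)\cdot\nabla\overline{h'} .$$
The vector fields $\nabla e_j/\la_j$ are orthogonal, with norm at most $1$. Expand the gradient and use Bessel's inequality in the differentiated index, or in $j_1$ for the first integral. The variance is $\lesssim\int\sigma_N^2(|h'|^2+|\nabla h'|^2)$, as required.

$(iii)$ By Lemma~\ref{lem:weyl} and $(ii)$, the variances at a given point are $O(L)$ and $O(L^3)$. We conclude by hypercontractivity and Lemma~\ref{lem:net}.
\end{proof}

Items $(i)$ and $(ii)$ bound the variance of $\langle F_N-F_R,e_j\rangle$ by both $R^{-2}\log^2R$ and $\la_j^{-2}\log^2(2\la_j)$, up to constants. Since $\#\{\la_j\le\la\}\lesssim\la^2$, this proves the convergence of $F_N$ and $E_NF_N$ in Proposition~\ref{prop:gauss}. It also gives
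\begin{equation}\label{Hm1}
\big\|\|F_N\|_{H^{-\eps}}\big\|_2\lesssim_\eps1,\qquad\big\|\|F_N-F_R\|_{H^{-1}}\big\|_2\lesssim R^{-1/2}.
\end{equation}
The convergence of $V_N$ follows from $(i)$, and that of $e^{-V_N}$ from the next variant of Nelson's estimate. All of Lemma~\ref{lem:static} then extends to $N=\infty$.

\begin{lemma}\label{lem:nelson}
There is $c_1>0$ such that $X_N:=\big(c_1\|F_N\|_{H^{-1}}^{4/3}-V_N\big)_+$ satisfies $\sup_N\int e^{qX_N}d\mu<\infty$ for every $q<\infty$.
\end{lemma}

\begin{proof}
Since $L^{4/3}\subset H^{-1}$, we have, for $R\geq2$,
$$\|F_R\|^{4/3}_{H^{-1}}\lesssim\int|E_R\phi|^4+\log^2R,\qquad V_R\ge\frac14\int|E_R\phi|^4-C\log^2R .$$
For small $c_1$, it follows that $X_N\le C_1\log^2R$ if $R\ge N$. If $R\le N$, it follows that
$$X_N\le C_1\log^2R+C\|F_N-F_R\|_{H^{-1}}^{4/3}+|V_N-V_R| .$$
By Lemma~\ref{lem:static}, \eqref{Hm1} and hypercontractivity, there is $c>0$ such that $\mu(X_N>C_1\log^2R+1)\lesssim e^{-R^c}$ for all $R\ge2$. This tail decays faster than any exponential.
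\end{proof}

\subsection{Proof of Proposition \ref{prop:basic}}\label{sec:transfer}

We begin with a transfer principle. Let $X\ge0$ satisfy $\|X\|_{L^p(\mu_{\vt_t})}\le\Lambda(p/p_0)^d$ for all $p\ge p_0$, where $p_0\ge2$. The set $\{X>e\Lambda(p/p_0)^d\}$ then has $\mu_{\vt_t}$-measure at most $e^{-p}$. By \eqref{adm}, $u(t)$ belongs to this set with probability $\lesssim_kp^{-k}$. Hence
\begin{equation}\label{transfer}
X(u(t))=\co(\Lambda).
\end{equation}
By scaling, the bounds of Section~\ref{sec:gauss} hold under $\mu_\vt$ for $F_N(\vt,\cdot)$, uniformly for bounded $\vt$. So \eqref{transfer} yields \eqref{tail} and the first bound in \eqref{free}, together with
$$\|F_N(\vt_t,u(t))\|_{H^{-\eps}}=\co(1),\qquad\|m(A)F_N(\vt_t,u(t))\|_{L^\infty}=\co(L^3).$$
The bound on $\sup_t\|u(t)\|_{H^{-\eps}}$ follows from \eqref{mild} and Doob's inequality for the martingale $e^{\imath tA}\Psi(t)$.

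For the second bound in \eqref{free}, write \eqref{mild} between $t$ and $t+s$. The operators $m(A)e^{-\imath s'A}E_N$ are multipliers, so the nonlinear term is $\co(sL^3)$. The noise term has the law of $\kappa\sqrt s\,m(A)\phi$, so it is $\co(s^{1/2}L)$. \qed

\subsection{Proof of Proposition \ref{prop:apriori}}

The modes $\la_j>N$ evolve linearly. They are independent of the other modes, and their law at time $t$ is the corresponding marginal of $\mu_{\vt_t}$. The process $x_t:=E_Nu^N(t)$ solves the finite-dimensional equation
$$dx_t=\mathbf b(t,x_t)\,dt+\kappa A^{-1/2}E_N\,dW,\qquad\mathbf b(t,x):=-\imath\big(Ax+E_NF_N(\vt_t,x)\big).$$
Since $\Real\langle\mathbf b(t,x),x\rangle=0$, It\^o's formula shows that the solution is global and that $\|x_t\|$ has locally bounded moments of all orders. The field $\mathbf b(t,\cdot)$ is Hamiltonian, with energy $\langle Ax,x\rangle+V_N(\vt_t,x)$. In particular it is divergence-free. We assume $\vt_0>0$ until the last step.

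\smallskip\noindent
\emph{Step 1: A weighted inequality.} Let $\mathfrak g_t\propto\exp(-\langle Ax,x\rangle/\vt_t)$ be the density of $\mu_{\vt_t}$ on $\Ran E_N$. Set
$$\Delta_*:=\sum_{\la_j\le N}\la_j^{-2}\partial_{x_j}\partial_{\bar x_j},\qquad U_t(x):=\vt_t^{-1}V_N(\vt_t,x).$$
Then $\partial_t\mathfrak g=\kappa^2\Delta_*\mathfrak g$. Conservation of the energy along $\mathbf b$ gives
$$\mathcal R:=\mathbf b\cdot\nabla\log\mathfrak g=\mathbf b\cdot\nabla U .$$

For a fixed path of the noise, the map $x_0\mapsto x_t$ preserves Lebesgue measure on its domain of definition. Its inverse is obtained by solving the equation for $\hat x_s=x_{t-s}$, which has drift $-\mathbf b(t-s,\cdot)$ and is driven by the Brownian motion $W(t-s)-W(t)$. By It\^o's formula,
$$s\mapsto\mathfrak g_{t-s}(\hat x_s)\exp\int_0^s\mathcal R(t-s',\hat x_{s'})\,ds'$$
is a nonnegative local martingale, hence a supermartingale. Changing variables from $x_0$ to $x_t$, we deduce that for every $\psi\ge0$
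\begin{equation}\label{FK0}
\E\Big[\psi(x_t)\exp\int_0^t\mathcal R(s,x_s)\,ds\Big]\le\int\psi\,\mathfrak g_t .
\end{equation}

Let $\tilde V_t$ and $\tilde F_t$ be the values of $V_N(1,\cdot)$ and $F_N(1,\cdot)$ at $x_t/\sqrt{\vt_t}$. Thus $U_t(x_t)=\vt_t\tilde V_t$. A direct computation shows that $(\partial_\vt+\Delta_*)V_N=0$. It\^o's formula therefore gives
$$\int_0^t\mathcal R(s,x_s)\,ds=U_t(x_t)-Z_t,\qquad Z_t:=\vt_0\tilde V_0-\kappa^2\int_0^t\tilde V_s\,ds+\mathfrak m_t,$$
where $\mathfrak m$ is a martingale with $d\langle\mathfrak m\rangle_t\lesssim\kappa^2\vt_t\|\tilde F_t\|_{H^{-1}}^2dt$. Replace $\psi$ by $\psi e^{-U_t}$ in \eqref{FK0} and reinsert the independent high modes. We obtain
\begin{equation}\label{FK}
\E\big[\psi(u^N(t))\,e^{-Z_t}\big]\le\int\psi\,e^{-U_t}\,d\mu_{\vt_t}.
\end{equation}

\smallskip\noindent
\emph{Step 2: Moments of $(Z_t)_+$.} Set
$$\Gamma_t:=(\tilde V_t)_-+c_1\vt_t\|\tilde F_t\|^{4/3}_{H^{-1}} .$$
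Then $\Gamma_t-\vt_t\tilde V_t\le(1+\vt_t)X_N(x_t/\sqrt{\vt_t})$. By \eqref{FK} and Lemma~\ref{lem:nelson}, $\E\,e^{\Gamma_t-Z_t}\lesssim1$. Fix $k\ge2$, and let
$$\mathfrak z(t):=1+\sup_{s\le t}\|(Z_s)_+\|_{L^k(\PP)}<\infty .$$
Since $\Gamma_t\le(\Gamma_t-Z_t)_++(Z_t)_+$, we get $\|\Gamma_t\|_{L^k(\PP)}\lesssim\mathfrak z(t)$. Next,
$$Z_t\le\vt_0|\tilde V_0|+\kappa^2\int_0^t\Gamma_s\,ds+|\mathfrak m_t|,\qquad d\langle\mathfrak m\rangle_t\lesssim\kappa^2\vt_t^{-1/2}\,\Gamma_t^{3/2}\,dt,$$
and $\int_0^t\kappa^2\vt_s^{-1/2}ds\le2\vt_t^{1/2}$. The Burkholder--Davis--Gundy inequality yields
$$\mathfrak z(t)\lesssim1+\int_0^t\mathfrak z(s)\,ds+\mathfrak z(t)^{3/4}.$$
By Young's inequality and Gr\"onwall's lemma, $\mathfrak z(T)\lesssim1$. This bound is uniform in $N$, and in $\vt_0$ as long as $\vt_0$ stays bounded.

\smallskip\noindent
\emph{Step 3: Conclusion.} For $\la>0$, inequality \eqref{FK} and Lemma~\ref{lem:nelson} give
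$$\PP(u^N(t)\in B)\le\PP(Z_t>\la)+e^\la\int_Be^{-U_t}d\mu_{\vt_t}\lesssim\la^{-k}+e^\la\mu_{\vt_t}(B)^{1/2}.$$
The choice $\la=\frac14(1+|\log\mu_{\vt_t}(B)|)$ proves \eqref{adm}.

Suppose finally that $\vt_0=0$. There is nothing to prove when $\vt_t=0$. Otherwise, fix $N$ and $t$, and let the initial temperature decrease to $0$. The variables $u^N(t)/\sqrt{\vt_t}$ converge in probability, and the constants above are uniform. The bound passes to the limit for open sets, and then to Borel sets by outer regularity of $\mu$. \qed

\section{Study of the stochastic objects II: the commutator}\label{sec:comm}

This section contains the proof of Proposition~\ref{prop:comm}. Let $R:=n^2$ and
$$\cc(\vt,u):=P_nF_R(\vt,u)-G_n(\vt,P_nu).$$
By \eqref{mild},
\begin{equation}\label{r}
\imath e^{\imath tA}r(t)=\int_0^te^{\imath sA}\big[P_n(F_N-F_R)+\cc\big](\vt_s,u(s))\,ds .
\end{equation}
Summing \eqref{tail} over the $O(n^2)$ modes $\la_j\le n$, we see that the first term contributes $\co(L/n)$. The term $\cc$ is not small at a fixed time, and we have to use its oscillations.

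\subsection{The commutator along the free flow}

Let $Y(s):=e^{\imath sA}\cc(1,e^{-\imath sA}\phi)$.

\begin{lemma}\label{lem:comm}
One has $\E\|Y(0)\|^2\lesssim L^3$ and $\E\big\|\int\eta_{1/n}Y\big\|^2\lesssim n^{-\gamma/8}L^5$.
\end{lemma}

\begin{proof}
Set $c_{\mathbf j}:=\int e_0e_1e_2e_3$ and $\Theta_{\mathbf j}:=\la_0^2-\la_1^2+\la_2^2-\la_3^2$. Then
$$Y(s)=\sum_{\mathbf j:\ \la_1,\la_2,\la_3\le R}e^{\imath s\Theta_{\mathbf j}}\,c_{\mathbf j}\,(\chi_0-\chi_1\chi_2\chi_3)\frac{:\!g_1\bar g_2g_3\!:}{\la_1\la_2\la_3}\,e_0 .$$
By Parseval's identity in $j_0$,
\begin{equation}\label{total}
\sum_{\mathbf j}\frac{c_{\mathbf j}^2}{(\la_1\la_2\la_3)^2}=\int\sigma_R^3\lesssim L^3 ,
\end{equation}
which is the first claim. For the second, we must bound
$$\sum_{\mathbf j}\frac{c_{\mathbf j}^2\,|\hat\eta(\Theta_{\mathbf j}/n)|^2\,(\chi_0-\chi_1\chi_2\chi_3)^2}{(\la_1\la_2\la_3)^2}.$$
Only the terms with $|\Theta_{\mathbf j}|\le n$ contribute. By symmetry we may assume $\la_3\le\la_1$.

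\smallskip
$\bullet$ \emph{Terms with $\la_2,\la_3\le\sqrt n$.} Here $\chi_2=\chi_3=1$ and $|\la_0^2-\la_1^2|\le2n$. Thus $|\chi_0-\chi_1|\lesssim1/n$. By \eqref{total}, these terms contribute $O(n^{-2}L^3)$.

\smallskip
$\bullet$ \emph{Terms with $\max(\la_2,\la_3)>\sqrt n$.} The factor $\chi_0-\chi_1\chi_2\chi_3$ vanishes unless some $\la_i$ exceeds $n/2$. Since $\la_0^2+\la_2^2\le2\la_1^2+n$, this forces $\la_1\ge n/4$. Let $M$ be the dyadic number with $M/2<\la_1\le M$. There are $O(L)$ possible values of $M$, and $\la_0\le2M$. For a given $M$, the contribution is
$$\lesssim M^{-2}\sum_{j_2,j_3}(\la_2\la_3)^{-2}\|\ca_{2M,1/n}F_{23}\|_{\HS}^2,\qquad F_{23}(s):=e^{\imath s(\la_2^2-\la_3^2)}e_2e_3 .$$
Take $K:=\lceil n^{1/8}\rceil$, let $S:=\bigcup_{D\le K}S_D$, and split
$$F_{23}=\1_{S^c}F_{23}+\Pi\1_SF_{23}+\sum_{D\le K}(1-\Pi)\1_{S_D}F_{23}.$$
By Lemma~\ref{lem:av}$(i)$ and (G2), the first piece contributes
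$$\lesssim\int_{S^c}\sigma_R^2\lesssim L^2K^{-\gamma}.$$
For the second piece we use Lemma~\ref{lem:av}$(i)$ again. One of the two weights $\la_2^{-2},\la_3^{-2}$ is at most $1/n$, and we sum over the corresponding index by \eqref{Pi}. This gives
$$\lesssim n^{-1}K^4\int\sigma_R\lesssim n^{-1/2}L .$$
Lemma~\ref{lem:av}$(ii)$ applies to each of the $O(L)$ remaining pieces. Together they contribute
$$\lesssim L^2K^{-1/2}\int\sigma_R^2\lesssim L^4K^{-1/2}.$$
Since $\gamma\le\frac12$, summing over $M$ completes the proof.
\end{proof}

\subsection{The commutator along the solution}

Let $\tau':=n^{-1/2}$ and
$$\overline\cc(\vt,\varphi):=\frac1{\tau'}\int_0^{\tau'}e^{\imath sA}\cc(\vt,e^{-\imath sA}\varphi)\,ds .$$
The free flow preserves $\mu$, so Lemma~\ref{lem:smooth} applies to $Y$. Combining it with Lemma~\ref{lem:comm}, hypercontractivity, scaling and \eqref{transfer}, we get
\begin{equation}\label{Cbar}
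\|\overline\cc(\vt_t,u(t))\|=\co(n^{-\gamma/16}L^{5/2}),\qquad\|\cc(\vt_t,u(t))\|=\co(L^{3/2}).
\end{equation}
The map $\cc$ is built from cubic polynomials in $E_Ru$ and $P_nu$, with coefficients $O(L)$ depending linearly on $\vt$. Hence \eqref{free} gives, for $0\le s\le\tau'$,
\begin{equation}\label{Clip}
\big\|\cc(\vt_{t+s},u(t+s))-\cc(\vt_t,e^{-\imath sA}u(t))\big\|=\co(n^{-1/4}L^5).
\end{equation}

Cut $[0,t]$ into intervals of length $\tau'$, starting from $0$. By \eqref{Cbar} and \eqref{Clip}, the integral of $e^{\imath sA}\cc(\vt_s,u(s))$ over each complete interval is $\co(\tau'n^{-\gamma/16}L^5)$. There are $O(1/\tau')$ such intervals in $[0,T]$. The integral over the last, incomplete interval is bounded, uniformly in $t\le T$, by
$$\Big(\tau'\int_0^T\|\cc(\vt_s,u(s))\|^2ds\Big)^{1/2}=\co(n^{-1/4}L^{3/2}).$$
Going back to \eqref{r}, we find $\sup_{t\le T}\|r(t)\|=\co(n^{-\gamma/20})$. This is the claim, as $2\nu=\gamma/20$. \qed

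\section{Estimate on the random operator}\label{sec:op}

We now prove Proposition~\ref{prop:op}. By Markov's inequality, it is enough to show that $\big\|\|\mathcal B_\phi\|\big\|_p\lesssim L\log L$ for $p:=L$. We fix
$$K:=\lceil L^{12}\rceil,\qquad K_0:=K^2,\qquad\theta:=L^{-14}.$$
Let $z(s):=e^{-\imath sA}P_n\phi$. For $f\in L^2$, we also write $f(s):=e^{-\imath sA}f$.

Given two free waves $y,y'$, define bilinear forms on $\Ran E_n$ by
\begin{align*}
\beta_D(y,y')(f,f')&:=\int ds\,\eta_\theta(s)\int_{S_D}\bar y\,\bar y'\,ff',\\
\beta_D^\circ(y,y')(f,f')&:=\int ds\,\eta_\theta(s)\int_{S_D}\big[\Pi(\bar yf)\,\bar y'f'+\Pi(\bar yf')\,\bar y'f\big],\qquad\beta_D^\#:=\beta_D-\beta_D^\circ,
\end{align*}
where all functions are evaluated at time $s$. These expressions are symmetric in $(y,y')$ and in $(f,f')$. The resonant part $\beta_D^\circ$ plays the role of the zero Fourier mode that is isolated in \cite{DFT}.

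We have $\theta/\tau=L^{-2}$ and $\big\|\|z(0)\|_{L^\infty}^2\big\|_p\lesssim L^2$. By Lemma~\ref{lem:smooth}, it therefore suffices to estimate $\sum_D\beta_D(z,z)$.

Call $D$ \emph{deep} if $K_0D\ge n$. There are $O(L)$ layers that are not deep. Set $z_D:=E_{K_0D}z$, so that $z_D=z$ when $D$ is deep. For $D$ not deep, let $M$ run over the numbers $2^iK_0D<2n$, $i\ge1$, and set
$$z^M:=(E_M-E_{M/2})z,\qquad\hat z^M:=(E_M+E_{M/2})z .$$
By telescoping,
\begin{equation}\label{decomp}
\begin{split}
\sum_D\beta_D(z,z)={}&\sum_{D\text{ deep}}\beta_D(z_D,z_D)+\sum_{D\text{ not deep}}\big[\beta_D^\#(z_D,z_D)+\beta_D^\circ(z,z)\big]\\
&+\sum_{D\text{ not deep}}\ \sum_M\beta_D^\#(z^M,\hat z^M).
\end{split}
\end{equation}

\subsection{Estimate for the low frequencies and the resonant part}

Let
$$X_1(s):=\sup_D\sup_{S_D}|z_D(s)|^2,\qquad X_2(s):=\max_q\frac1{|q|}\int_q|z(s)|^2,$$
where $q$ runs over the cells of the layers that are not deep. On each cell, $|\Pi(\bar zf)|^2\le\Pi(|z|^2)\Pi(|f|^2)$. Each form in the first line of \eqref{decomp} only involves the restrictions of $f(s)$ and $f'(s)$ to $S_D$, and the layers are disjoint. Hence the whole first line has norm
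$$\lesssim\int|\eta_\theta(s)|\,(X_1+X_2)(s)\,ds .$$
The laws of $X_1(s)$ and $X_2(s)$ do not depend on $s$, so we may take $s=0$.

By Lemma~\ref{lem:weyl}, the variance of $z_D(x)$ at a point $x\in S_D$ is at most
$$\sigma_{K_0D}(x)\lesssim\log(2+8K_0)\lesssim\log L .$$
This is where the Dirichlet condition enters. Apply Lemma~\ref{lem:net} to each layer that is not deep, and to the union of the deep ones. We obtain $\|X_1\|_p\lesssim L\log L$.

Now let $q\subset S_D$ be a cell, and let $y:=z-z_D$, which only contains modes $\la_j>K_0D$. The mean of $|y|^2$ over $q$ has expectation $O(L)$. By Bessel's inequality, its variance is at most
$$\sum_{K_0D<\la_j,\la_k\le n}\frac1{\la_j^2\la_k^2}\Big(\frac1{|q|}\int_qe_je_k\Big)^2\lesssim\frac L{(K_0D)^2|q|}=\frac L{K^2}.$$
By hypercontractivity, this mean is $O(L)$ in $L^p(\mu)$. There are $O(n^2)$ cells, and $|z|^2\le2|z_D|^2+2|y|^2$. Thus $\|X_2\|_p\lesssim L\log L$.

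\subsection{Estimate for the non-resonant part}

The second line of \eqref{decomp} has $O(L^2)$ terms. The following lemma therefore completes the proof of Proposition~\ref{prop:op}.

\begin{lemma}\label{lem:nonres}
For each of these terms, $\big\|\|\beta_D^\#(z^M,\hat z^M)\|\big\|_p\lesssim L^{3/2}K^{-1/4}\le L^{-3/2}$.
\end{lemma}

We use the matrix Gaussian series inequality. For $d_1\times d_2$ matrices $X_j$,
\begin{equation}\label{NCK}
\Big\|\big\|\textstyle\sum_jg_jX_j\big\|\Big\|_p\lesssim\big(p+\log(d_1+d_2)\big)^{1/2}\max\Big(\big\|\sum_jX_jX_j^*\big\|,\big\|\sum_jX_j^*X_j\big\|\Big)^{1/2}.
\end{equation}
It follows by integrating the tail bound of \cite[Theorem 1.5]{Tropp}, applied to the real and imaginary parts of the $g_j$'s.

\begin{proof}[Proof of Lemma~\ref{lem:nonres}]
\emph{Step 1: Reduction to flattenings.} Write $z^M(s)=\sum_ja_jg_je_j(s)$ and $\hat z^M(s)=\sum_ka'_kg_ke_k(s)$. The coefficients are real, vanish for frequencies above $\min(M,n)$, and satisfy
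\begin{equation}\label{weights}
|a_j|\le2/M,\qquad\sum_k(a_k')^2e_k(x)^2\lesssim L .
\end{equation}
The matrix of our form, with indices $(l,l')$, is $\sum_{j,k}\bar g_j\bar g_k\,T_{jkll'}$, where
$$T_{jkll'}:=a_ja'_k\,\beta_D^\#\big(e_j(\cdot),e_k(\cdot)\big)(e_l,e_{l'}).$$
Each entry contains the factor $\hat\eta\big(\theta(\la_j^2+\la_k^2-\la_l^2-\la_{l'}^2)\big)$. Since $1/\theta\le M^2$, we may restrict the indices to $\la_l,\la_{l'}\le2M$.

Let $(g'_j)$ be an independent copy of $(g_j)$. Because $\E[g'_jg'_k]=0$, the conditional expectation of $(g_j+g_j')(g_k-g_k')$ given $g$ equals $g_jg_k$. The families $(g\pm g')/\sqrt2$ are independent and standard. By Jensen's inequality, we may thus replace $\bar g_j\bar g_k$ by $g_jg'_k$, at the cost of a factor $2$.

Now apply \eqref{NCK} in $g$, and then in $g'$. All dimensions are $n^{O(1)}$. The $L^p$ norm that we seek is therefore $\lesssim L$ times the largest operator norm of the four matrices obtained from $T$ by grouping the indices as
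$$(l,j\,|\,l',k),\qquad(l,j,k\,|\,l'),\qquad(l,k\,|\,l',j),\qquad(l\,|\,l',j,k).$$
Since $T$ is symmetric in $(l,l')$, only the first two need to be considered. We split $T=T'-T''$, where
\begin{align*}
T'_{jkll'}&:=a_ja'_k\int ds\,\eta_\theta(s)\int_{S_D}\overline{e_j(s)}\,e_l(s)\,(1-\Pi)\big(\overline{e_k(s)}\,e_{l'}(s)\big),\\
T''_{jkll'}&:=a_ja'_k\int ds\,\eta_\theta(s)\int_{S_D}\Pi\big(\overline{e_j(s)}\,e_{l'}(s)\big)\,\overline{e_k(s)}\,e_l(s).
\end{align*}

\smallskip\noindent
\emph{Step 2: The tensor $T'$.} Since $M\ge K_0D$ and $D\gtrsim1$, the hypotheses of Lemma~\ref{lem:av}$(ii)$ hold at frequency $2M$. Hence, for every function $F(s,x)$,
\begin{equation}\label{dual}
\sum_{l,j}a_j^2\,\Big|\int ds\,\eta_\theta(s)\int_{S_D}\overline{e_j(s)}\,e_l(s)\,(1-\Pi)F(s)\Big|^2\lesssim K^{-1/2}\|F\|_\theta^2 .
\end{equation}
For the first flattening, let $(f_k)$ be functions with $\sum_k\|f_k\|^2=1$, and take $F(s)=\sum_ka'_k\overline{e_k(s)}f_k(s)$. By \eqref{weights} and the Cauchy--Schwarz inequality, $\|F(s)\|^2\lesssim L$.

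For the second flattening, let $\|f\|=1$. Apply \eqref{dual} to each $F_k(s)=a'_k\overline{e_k(s)}f(s)$, and note that $\sum_k\|F_k(s)\|^2\lesssim L$. Both flattenings of $T'$ thus have norm $\lesssim L^{1/2}K^{-1/4}$.

\smallskip\noindent
\emph{Step 3: The tensor $T''$.} Here it is enough to work at a fixed time $s$. The time phases act by unitary maps, so we may take $s=0$.

Testing the first flattening against two unit vectors gives
$$\int_{S_D\times S_D}\Pi(x,y)\,J(x,y)\sum_ka'_ke_k(x)f_k(y)\,dx\,dy ,$$
where $\sum_k\|f_k\|^2=1$ and, by \eqref{weights}, $\|J\|_{L^2(\Omega^2)}\le2/M$. The square of the inner sum is $\lesssim L\sum_k|f_k(y)|^2$. By \eqref{Pi}, the integral is $\lesssim L^{1/2}KD/M$.

For the second flattening, let $\|f\|=1$. Use Bessel's inequality in $l$, then \eqref{weights}, then \eqref{Pi}:
$$\sum_{l,j,k}a_j^2(a'_k)^2\Big|\int_{S_D}\Pi(e_jf)\,e_ke_l\Big|^2\lesssim\frac L{M^2}\sum_j\|\1_{S_D}\Pi(e_jf)\|^2\le L\,\frac{(KD)^2}{M^2}.$$
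Since $KD/M\le1/K$, both flattenings of $T''$ have norm $\lesssim L^{1/2}K^{-1}$. The lemma follows.
\end{proof}

\appendix

\section{Proofs of the deterministic lemmas}

\subsection{Proof of Lemma \ref{lem:weyl}}

Let $t:=R^{-2}$. Let $\mathfrak t$ be the exit time from $\Omega$ of the Brownian motion with generator $\Delta$. The Dirichlet heat kernel is dominated by $h_t$, so
$$\sum_{\la_j\le R}e_j(x)^2\lesssim p_t(x,x)=\int p_{t/2}(x,y)\,p_{t/2}(y,x)\,dy\lesssim t^{-1}\,\PP_x(\mathfrak t>t/2).$$
Suppose that $\delta(x)\le\sqrt t$, and let $r:=(\delta(x)\sqrt t)^{1/2}\ge\delta(x)$. A path that survives up to time $t/2$ either leaves $B(x,r)$ before leaving $\Omega$, or lies in $B(x,r)$ at time $t/2$. By (G1),
$$\PP_x(\mathfrak t>t/2)\lesssim(\delta(x)/r)^\gamma+r^2/t\lesssim(R\delta(x))^{\gamma/2}.$$
This proves the first bound. The second follows by summing over dyadic blocks. \qed

\subsection{Proof of Lemma \ref{lem:net}}

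Let $f\in\Ran E_R$ with $\|f\|=1$, and let $r:=R^{-1-12/\gamma}$. If $\delta(x)\le r$, then Lemma~\ref{lem:weyl} gives
$$|f(x)|\lesssim R\,(Rr)^{\gamma/4}=R^{-2}.$$
If $\delta(x)>r$, the interior gradient estimate for the Laplacian gives, on $B(x,r/2)$,
$$|\nabla f|\lesssim r^{-1}\|f\|_{L^\infty}+r\|\Delta f\|_{L^\infty}\lesssim r^{-1}R^3 .$$
It suffices to take for $S'$ a maximal $rR^{-5}$-separated subset of $S\cap\{\delta>r\}$. \qed

\subsection{Proof of Lemma \ref{lem:par}}

Let $\psi$ be a smooth cut-off equal to $1$ on $B(x,1/(4D))$ and supported in $B(x,1/(2D))\subset\Omega$, with $|\nabla^k\psi|\lesssim D^k$ for $k\le2$. Set $q_\zeta:=\psi\,h_\zeta(x-\cdot)\in C_c^\infty(\Omega)$. By \eqref{square},
\begin{equation}\label{gtail}
\|h_\zeta\|_{L^2(|y|\ge1/(4D))}\lesssim a^{-1/2}e^{-c/(D^2b)}\lesssim a^{-1/2}D^2b .
\end{equation}
This already bounds $q_\zeta-h_\zeta(x-\cdot)$. The function
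$$\mathfrak e_\zeta:=(\partial_\zeta-\Delta)q_\zeta=-2\nabla\psi\cdot\nabla\big[h_\zeta(x-\cdot)\big]-(\Delta\psi)\,h_\zeta(x-\cdot)$$
is supported at distance comparable to $1/D$ from $x$. Since $|\zeta|\le2b\le2D^{-2}$, it is pointwise $\lesssim|\zeta|^{-1}|h_\zeta(x-\cdot)|$.

Replacing $\zeta$ by $t\zeta$, with $0<t\le1$, replaces $(a,b)$ by $(ta,tb)$. By \eqref{gtail},
$$|\zeta|\,\|\mathfrak e_{t\zeta}\|\lesssim t^{-1/2}a^{-1/2}D^2b .$$
As $t\to0$, $\int q_{t\zeta}e_j\to e_j(x)$ for each $j$, because $e_j$ is continuous in $\Omega$. Differentiate $e^{(1-t)\zeta\Delta}q_{t\zeta}$ with respect to $t$, mode by mode, and integrate over $(0,1]$. This gives
$$q_\zeta-p_\zeta(x,\cdot)=\zeta\int_0^1e^{(1-t)\zeta\Delta}\,\mathfrak e_{t\zeta}\,dt .$$
The operators $e^{(1-t)\zeta\Delta}$ are contractions on $L^2(\Omega)$, and the lemma follows. \qed

\end{document}
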